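# The Fisher–KPP equation with arbitrary initial data: an entropy formula in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the large-time behaviour of the Fisher–KPP equation in $\mathbb R^d$ for every measurable initial datum with values in $[0,1]$, uniformly in the datum. The solution is controlled, with optimal logarithmic factors, by one explicit quantity: the linearized evolution of $u_0\log(e/u_0)$, after smoothing $u_0$, divided by $t$. A measure-valued version of this quantity determines the solution up to $o(1)$. This extends Bramson's one-dimensional theory to all dimensions and all data. As applications we prove two conjectures of Hamel and Rossi, on limiting profiles and on the logarithmic lag.

## 1. Introduction

Let $d\ge1$ and consider
$$u_t=\Delta u+f(u),\qquad u(0,\cdot)=u_0:\mathbb R^d\to[0,1]\ \text{ measurable},\tag{1.1}$$
where
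$$f\in C^2([0,1]),\quad f(0)=f(1)=0,\quad f>0\text{ on }(0,1),\quad f'(0)=1,\quad f(u)/u\text{ is nonincreasing}.\tag{F}$$
Let $\Phi$ be the front of minimal speed: $\Phi''+2\Phi'+f(\Phi)=0$, $\Phi(-\infty)=1$, and $\Phi(z)\sim ze^{-z}$ as $z\to+\infty$. The basic problem is to find, from $u_0$, where the solution passes from $0$ to $1$ and what it looks like there.

### Previous results

For $d=1$, Bramson [3] characterized the front-like data that converge to a travelling wave and located the wave up to $o(1)$. PDE proofs exist for localized data [8, 17]. Exponential tails with algebraic prefactors were treated by Alfaro–Giletti–Xiao [1] up to $O(1)$, and by Zhang [21] up to $o(1)$. The last paper is our starting point.

For $d\ge2$, sharp results are known in special geometries:

- compactly supported data (Gärtner [5], Ducrot [4], Roquejoffre–Rossi–Roussier-Michon [19]);
- data trapped between two planar steps (Roquejoffre–Roussier-Michon [20]);
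- the exterior of a ball, through branching Brownian motion (Mallein [13]).

For general indicator data, Hamel and Rossi [9, 10] proved logarithmic bounds on the front and, under a convexity-type condition, asymptotic one-dimensional symmetry. They left the limiting profile and the exact lag as conjectures.

Entire solutions were constructed from measures by Hamel and Nadirashvili [7]. For concave $f$, Guo, Wang and Zhou [6] recently proved that every entire solution is a limit of these, and represented the critical ones by measures on the sphere. That identifies the possible limits of (1.1). It does not say which limit a given datum produces, or where.

### Results

Write
$$K_t(y)=(4\pi t)^{-d/2}e^{t-|y|^2/4t},\qquad P_tv=K_t*v,\qquad h(u)=u\log(e/u).$$
Thus $w(t,x)=P_tu_0(x)$ solves the linearized equation. Put $\bar u_0=e^{\Delta}u_0$ and
$$\boxed{\,M(t,x)=\frac{e^t}{t}\;e^{(t-1)\Delta}\big[h(\bar u_0)\big](x).\,}$$

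**Theorem 1 (location).** There is $C=C(d,f)$ such that for all $u_0\not\equiv0$, $t\ge2$ and $x\in\mathbb R^d$, with $m=\min(M(t,x),1)$,
$$C^{-1}\frac{m}{\log(e/m)}\le u(t,x)\le C\,m\log(e/m).$$
Moreover, $u(t,x)\to1$ as $M(t,x)\to\infty$, uniformly in $(u_0,t,x)$.

Both bounds are optimal. The lower one is attained by small constant data at $t=2$, and the upper one by the front $\Phi$.

To describe the shape of the solution, let $B$ be the open unit ball and $\pi$ the nearest-point projection onto $\bar B$. Let $\mathcal M$ be the space of finite nonnegative measures on $\bar B$, with the weak topology. For bounded $v\ge0$ define
$$\mathfrak m_\tau[v]=\text{the image of }\ \tau^{-1}K_\tau(y)v(y)\,dy\ \text{ under }\ y\mapsto\pi(y/2\tau).$$
Let $\mathcal E$ be the set of solutions on $\mathbb R\times\mathbb R^d$ with $0\le u<1$, with locally uniform convergence. By the strong maximum principle, the only other entire solution with values in $[0,1]$ is $1$.

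**Theorem 2 (profiles).** For $u\in\mathcal E$ the limit $\mu^u=\lim_{\tau\to\infty}\mathfrak m_\tau[h(u(-\tau,\cdot))]$ exists. The map $u\mapsto\mu^u$ is a homeomorphism from $\mathcal E$ onto $\mathcal M$, and $u\le v$ if and only if $\mu^u\le\mu^v$. Its inverse $\mu\mapsto U_\mu$ satisfies
$$U_{m\delta_\xi}(s,x)=\Phi(-\xi\cdot x-2s-\log m)\qquad(|\xi|=1,\ m>0).$$

For a solution of (1.1), set
$$\mu_{r,t,x}=\mathfrak m_{t-r}\big[h(u(r,x+\cdot))\big],\qquad \nu_{t,x}=e\,\mathfrak m_{t-1}\big[h(\bar u_0(x+\cdot))\big].$$
The measure $\nu_{t,x}$ is explicit in $u_0$ and has mass $\frac t{t-1}M(t,x)$.

**Theorem 3 (asymptotics up to $o(1)$).**

(a) Let $\varepsilon>0$ and let $\mathcal K\subset\mathbb R^{1+d}$ be compact. There is $R=R(d,f,\varepsilon,\mathcal K)$ such that for all $u_0$, all $x$, all $r\ge R$ and all $t\ge r+R$,
$$\sup_{(s,y)\in\mathcal K}\big|u(t+s,x+y)-U_{\mu_{r,t,x}}(s,y)\big|\le\varepsilon .$$

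(b) Let $u_n$ be solutions with arbitrary data, let $t_n\to\infty$, and suppose that their measures $\nu_{t_n,x_n}$ converge to $\nu\in\mathcal M$. Then every limit point of $u_n(t_n+\cdot,x_n+\cdot)$ equals $U_\mu$ for some $\mu$ with $C^{-1}\nu\le\mu\le C\nu$, where $C=C(d,f)$. If also $w_n(t_n,x_n)=o(t_n)$, then $u_n(t_n+\cdot,x_n+\cdot)\to U_\nu$.

Taking $r=R$ in (a), the nonlinear equation has to be solved only for a bounded time, independent of the datum. A Gaussian integral and the fixed map $\mu\mapsto U_\mu$ then give the solution at all later times and all points. In the last case of (b), even this initial step is unnecessary.

Theorems 1 and 3(b) show that along any sequence of data and points with $t\to\infty$,
$$u(t,x)\to0\iff M(t,x)\to0,\qquad u(t,x)\to1\iff M(t,x)\to\infty.\tag{1.2}$$

Theorems 1 and 3 are the main new results. For concave $f$, Theorem 2 overlaps with [6]. We prove it independently because we need this particular formula for $\mu^u$, and its continuity up to the unit sphere.

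### Applications

Call a measurable set $A$ *thick* if there are $R_0,\kappa_0>0$ with $|A\cap B_{R_0}(y)|\ge\kappa_0$ for all $y\in A$. The interior condition used in [9] implies thickness. Following [9], for $x\notin\bar A$ let
$$\mathcal O(x)=\sup\Big\{\tfrac{x-a}{|x-a|}\cdot\tfrac{y-a}{|y-a|}:\ a\in\bar A,\ |x-a|=\operatorname{dist}(x,A),\ y\in A\setminus\{a\}\Big\}.$$

**Corollary 4.** Let $u_0=\mathbf 1_A$ with $A$ thick.

(a) The equivalences (1.2) hold with $w/t$ in place of $M$, uniformly over sets with given $R_0,\kappa_0$.

(b) Every limit of $u(t_n+\cdot,x_n+\cdot)$ with $t_n\to\infty$ is either $1$ or $U_\mu$ with $\mu$ carried by the unit sphere.

(c) Suppose that $\limsup\mathcal O(x)\le0$ as $\operatorname{dist}(x,A)\to\infty$, as holds when $A$ is convex. Then every such limit is $0$, $1$, or a planar front of minimal speed.

Part (c) is the identification of profiles conjectured in [9, Conjecture 8.1].

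Part (a) has a probabilistic form, by McKean's formula [14]. Consider binary branching Brownian motion with generator $\Delta$ and branching rate $1$, and let $A_t$ be any unions of unit cubes. The probability that $A_t$ contains a particle at time $t$ tends to $0$ exactly when the expected number of particles in $A_t$ is $o(t)$. It tends to $1$ exactly when that number is $\gg t$.

**Corollary 5.** Let $d\ge2$ and $u_0=\mathbf 1_{\{x_d\le\gamma(x')\}}$. Fix $m\in(0,1)$ and define $X$ by $u(t,x',X(t,x'))=m$. The following hold as $t\to\infty$, locally uniformly in $x'$.

(a) If $\gamma$ is Lipschitz and $|\gamma(x')|\le C\log(2+|x'|)$, then
$$X(t,x')=2t-\tfrac32\log t+\log\big(e^{t\Delta_{x'}}e^{\gamma}\big)(x')+O(1).$$

(b) If $\gamma$ is locally bounded and $\gamma(x')/\log|x'|\to\alpha\in\mathbb R$ at infinity, then
$$X(t,x')=2t-\tfrac12\big(3-\max(\alpha,1-d)\big)\log t+o(\log t).$$

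Part (b) proves the conjecture in [10, Section 4] that the bound (4.8) there is sharp.

**Corollary 6.** Let $u_0(y)\sim a(y/|y|)\,|y|^ke^{-|y|}$ as $|y|\to\infty$, with $a$ continuous and positive, and suppose $\kappa=k+\frac{d+3}2\ge0$. Put $\Gamma_\kappa(t)=\Gamma(\kappa/2)t^{\kappa/2}$ if $\kappa>0$, and $\Gamma_0(t)=\log t$. Then
$$\sup_{x\ne0}\Big|u(t,x)-\Phi\big(|x|-X(t)-\log a(x/|x|)\big)\Big|\to0,\qquad X(t)=2t-\tfrac{d+2}2\log t+\log\frac{2^k\,\Gamma_\kappa(t)}{\sqrt\pi}.$$

This is the $d$-dimensional form, with explicit constant, of the critical-tail theorem of [3, 21].

### Method

We show that $(t-r)^{-1}P_{t-r}[h(u(r))](x)$ is almost independent of $r$. The factor $\log(e/u)$ measures the distance to the front, so no barrier adapted to the geometry of $u_0$ is needed.

Integrating an entropy against a backward heat kernel is in the spirit of Perelman [18]. Treating the nonlinearity as an absorbing wall goes back to [5, 8]. The factor $\varepsilon\log(1/\varepsilon)$ appears for small amplitudes in [15, 6].

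Constants $c,C>0$ depend only on $d$ and $f$ unless stated otherwise.

## 2. Pointwise estimates

Put $q(u)=1-f(u)/u$ and $g(u)=uq(u)$. Since $q'(u)=-\int_0^1sf''(su)\,ds$ and $uq''=-f''-2q'$, assumption (F) gives
$$0\le q\le1,\qquad q'\ge0,\qquad q+uq'+u^2|q''|\le Cu.$$
The function $h$ is increasing and concave on $[0,1]$, with $u\le h(u)\le1$. By comparison,
$$e^{s\Delta}u(r)\le u(r+s)\le P_su(r).\tag{2.1}$$
We also use two elementary Gaussian bounds, valid for $\tau\ge1$:
$$\int_{|y|>4\tau}K_\tau(y)\Big(1+\frac{|y|^2}{\tau^2}\Big)dy\le Ce^{-\tau},\qquad K_{\tau-T}(y)\ge e^{-9T}K_\tau(y)\quad(|y|\le4\tau,\ \tau\ge2T).\tag{2.2}$$

Assume $u_0\not\equiv0$ and set $\ell=\log(e/u)\ge1$.

**Lemma 7.** For $t>0$,
$$|\nabla\ell|^2\le1+\frac\ell t,\qquad \Delta\ell\le C\Big(\frac1t+\frac1{\ell^2}\Big).$$

The first inequality follows Hamilton [11], and appears for concave $f$ in [6]. The second is an inequality of Li–Yau type [12]. Its error term $\ell^{-2}$ is what makes the rest of the argument work.

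*Proof.* By approximation, assume that $u_0$ is smooth, has bounded derivatives, and has positive infimum. On bounded time intervals the functions below are then bounded strong solutions of equations with bounded coefficients, so the maximum principle applies.

Let $p=|\nabla\ell|^2$, $D=\Delta\ell$ and $\mathcal L=\partial_t-\Delta+2\nabla\ell\cdot\nabla$. From $\ell_t=\Delta\ell-p-1+q$ we get
$$\mathcal L\ell=p-1+q,\qquad \mathcal Lp=-2|\nabla^2\ell|^2-2uq'p,$$
$$\mathcal LD=-2|\nabla^2\ell|^2-uq'D+(uq'+u^2q'')p.$$
Hence $\mathcal L[t(p-1)-\ell]\le0$, which proves the first inequality.

Let $Z=t^{-1}+\ell^{-2}$. Using $p\le1+\ell/t$ and $u=e^{1-\ell}$, we obtain
$$\mathcal LD\le-\tfrac2dD^2-uq'D+CZ^2,$$
$$\mathcal LZ=-t^{-2}-2\ell^{-3}(p-1+q)-6\ell^{-4}p\ge-CZ^2.$$
For a large constant $C_1$, the function $C_1Z$ is therefore a supersolution of the inequality satisfied by $D$. It exceeds $D$ for small $t$, so $D\le C_1Z$. ∎

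In particular, $\sqrt{\ell(r,\cdot)}$ is $1$-Lipschitz for $r\ge1$. The hair-trigger effect [2] states that every nonzero solution tends to $1$ locally uniformly. Combining these facts, for all $c,\delta\in(0,1)$ there is $T=T(c,\delta,d,f)$ such that
$$r\ge1,\quad u(r,y)\ge c\quad\Longrightarrow\quad u(r+T,y)\ge1-\delta.\tag{2.3}$$

**Lemma 8.** We have $h(\bar u_0)\le h(u(1))\le e\,h(\bar u_0)\le h(u(1))+C\bar u_0$.

*Proof.* The first two inequalities follow from $\bar u_0\le u(1)\le e\bar u_0$.

Nelson's hypercontractive inequality [16], from $L^{2-s}$ to $L^2$ of the Gaussian measure, gives for $0<s<1$
$$e^{(1-s)\Delta}\big[(e^{s\Delta}u_0)^2\big]\le\big(e^\Delta u_0^{2-s}\big)^{2/(2-s)}\le\bar u_0^{\,1+s/2}.$$
By Duhamel's formula, $g(u)\le Cu^2$ and (2.1),
$$e\bar u_0-u(1)\le C\int_0^1\bar u_0^{\,1+s/2}\,ds\le \frac{C\bar u_0}{\log(e/\bar u_0)}.$$
Therefore
$$e\,h(\bar u_0)-h(u(1))=(e\bar u_0-u(1))\log\frac e{\bar u_0}+u(1)\log\frac{u(1)}{\bar u_0}\le C\bar u_0.\qquad∎$$

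## 3. The entropy is almost conserved

Fix $t\ge2$. By translation take $x=0$, and write $M=M(t,0)$ and $w=w(t,0)$. For $0<r<t$ put
$$\tau=t-r,\qquad \xi=\frac y{2\tau},\qquad z=\tau(1-|\xi|^2),\qquad b=\ell-z,\qquad \eta=\xi+\nabla\ell .$$
Then
$$K_\tau u=(4\pi\tau)^{-d/2}e^{1-b},\qquad \nabla(K_\tau u)=-\eta K_\tau u.\tag{3.1}$$
Define
$$\langle F\rangle=\frac1\tau\int K_\tau(y)\,u(r,y)\,F\,dy,$$
and the following functions of $r$:
$$E=\langle\ell\rangle,\qquad S=\langle\sqrt\ell\rangle,\qquad G=\langle\ell^{-3/2}\rangle,\qquad N=\tau\langle1\rangle.$$
Thus $E(r)$ is the mass of $\mu_{r,t,0}$. We have
$$N'=-\int K_\tau\, g(u)\le0,\qquad u(t,0)\le N\le w.$$
Lemma 8 gives
$$M/e\le E(1)\le2M,\qquad |E(1)-M|\le C(w+M)/t.\tag{3.2}$$

**Lemma 9.** Let $\varphi(r,\ell)$ be smooth, with $\varphi$ and its derivatives of polynomial growth in $\ell$. Writing primes on $\varphi$ for $\partial_\ell$,
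$$\frac d{dr}\langle\varphi\rangle=\Big\langle\partial_r\varphi+(\varphi'-\varphi'')|\eta|^2+\varphi''-q(\varphi-\varphi')+\frac{\varphi-d\varphi'+(\varphi'+\varphi'')(b-\ell)}\tau\Big\rangle.\tag{3.3}$$

*Proof.* By Lemma 7, $\ell$ and $\nabla\ell$ grow at most polynomially in $y$, which justifies the integrations by parts. With $p=|\nabla\ell|^2$,
$$(\partial_r-\Delta-1)(u\varphi)=u\big[\partial_r\varphi+(\varphi'-\varphi'')p-\varphi'-q(\varphi-\varphi')\big].$$
So $\frac d{dr}\langle\varphi\rangle$ is $\langle\varphi\rangle/\tau$ plus $\langle\,\cdot\,\rangle$ of the expression in square brackets.

By (3.1), $\langle\operatorname{div}V\rangle=\langle V\cdot\eta\rangle$. Taking $V=\varphi'\xi$ gives
$$\langle(\varphi'-\varphi'')\,\xi\cdot\eta\rangle=\Big\langle\frac{d\,\varphi'}{2\tau}-\varphi''|\xi|^2\Big\rangle.$$
Now substitute $p=|\eta|^2-2\xi\cdot\eta+|\xi|^2$, and then $|\xi|^2=1+(b-\ell)/\tau$. ∎

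**Lemma 10.** Let $r\ge1$ and $\tau\ge2$.

(a) $\langle|\eta|^2\rangle\le C\langle\ell^{-2}+r^{-1}+\tau^{-1}\rangle$.

(b) We have $b\ge-\log\big((4\pi\tau)^{d/2}N\big)$. Also, for every measurable $v:\mathbb R^d\to[0,1]$ and $\varepsilon\in(0,1]$,
$$\int K_\tau v\,\big(\log(e/v)-z\big)_+\le C\log(\tau/\varepsilon)\int K_\tau v+\varepsilon.$$

(c) For each $L>1$ there are $T_L,C_L$ such that, if $1\le r_1\le r_2$ and $\tau_2:=t-r_2\ge2T_L$, then
$$\int_{r_1}^{r_2}\langle\mathbf 1_{\ell\le L}\rangle\,dr\le C_L\Big[\langle1\rangle(r_1)+\int_{r_1}^{r_2}\frac{\langle1\rangle}\tau\,dr+\frac{e^{-\tau_2}}{\tau_2}\Big].$$

*Proof.* (a) We have $\langle|\eta|^2\rangle=\langle\operatorname{div}\eta\rangle=\langle\Delta\ell+d/2\tau\rangle$. Apply Lemma 7.

(b) Completing the square gives $K_\tau(y)K_1(y-y')\le K_{\tau+1}(y')$. By (2.1), it follows that $K_\tau u(r)\le N(r-1)\le eN(r)$. With (3.1), this is the lower bound on $b$.

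Let $b_v=\log(e/v)-z$, so that $b_v\ge-z$. On the set $\{b_v>L\}$, where $L>0$,
$$K_\tau v\,b_v\le e^{1-b_v}b_v\le Ce^{-L/4}\min(1,e^{z/4}).$$
The integral of the right side is at most $Ce^{-L/4}\tau^d$. Take $L=C\log(\tau/\varepsilon)$.

(c) Since $g(1)=1$, (2.3) provides $T=T_L\ge1$ such that $\mathbf 1_{\ell(r,y)\le L}\le2g(u(r+T,y))$. By (2.2),
$$\tau\langle\mathbf 1_{\ell\le L}\rangle\le-C_LN'(r+T)+Ce^{-\tau}.$$
Divide by $\tau$, integrate by parts, and use $N(r+T)\le N(r)$. ∎

Young's inequality gives, for every $\kappa>0$ and $s\ge1$,
$$s^{-3/4}+\frac{\sqrt\ell}s\le\kappa\,\ell^{-3/2}+C_\kappa s^{-5/4}\ell.\tag{3.4}$$

For $\varepsilon\in(0,1]$ set $\lambda=\log(e/\varepsilon)$ and $\beta=\sqrt{r\tau/t}$. Define the total error and a Gronwall weight by
$$Q=\Big\langle\ell^{-2}+r^{-1}+\tau^{-3/4}+\frac{\sqrt\ell+\lambda}\tau\Big\rangle+\frac\varepsilon{\tau^2},\qquad \omega=r^{-5/4}+\tau^{-5/4}+\frac\lambda{\tau\beta}.$$

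**Proposition 11 (upper bound).** There is $C_0=C_0(d,f)$ such that, on the interval
$$I_\varepsilon=\{r\in[1,t):\ t\tau\ge C_0^2\lambda^2r\}\ \supset\ [1,\,t-C_0^2\lambda^2],$$
we have
$$\sup_{I_\varepsilon}E+\int_{I_\varepsilon}(G+Q)\,dr\le C(M+\varepsilon).\tag{3.5}$$
If $\varepsilon=1$, then for $r_1\le r_2$ in $I_1$,
$$\int_{r_1}^{r_2}Q\,dr\le C\Big[S(r_1)+(M+1)\big(r_1^{-1/4}+(t-r_2)^{-1/4}\big)\Big].\tag{3.6}$$

*Proof.* We will choose a small $\delta>0$, and then $C_0\ge1/\delta$ large. Considering $r\le t/2$ and $r\ge t/2$ separately shows that $\tau\ge C_0\lambda/2$ on $I_\varepsilon$. So Lemma 10 applies with $L=\delta^{-2}$, and $e^{-\tau}\le\varepsilon$. Until $\delta$ is fixed, $C$ does not depend on it.

*Three test functions.* Suppose that $0\le-\varphi''\le\varphi'\le\min(1,\varphi)$. Then (3.3) and Lemma 10(a),(b) give
$$\frac d{dr}\langle\varphi\rangle\le\Big\langle\partial_r\varphi+\varphi''+\frac{\varphi-(\varphi'+\varphi'')\ell}\tau\Big\rangle+CQ.\tag{3.7}$$
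The choices $\varphi=\ell$ and $\varphi=\sqrt\ell$ yield
$$E'\le CQ,\qquad S'\le-\tfrac14G+CQ.\tag{3.8}$$

The third choice is
$$\varphi=\frac{\lambda r}t\big(1-e^{-\ell/a}\big),\qquad a=1+\delta\beta.$$
It satisfies the hypotheses of (3.7). Indeed, it is concave and vanishes at $\ell=0$, we have $a\ge1$, and
$$\varphi'\le\frac\lambda\delta\sqrt{\frac r{t\tau}}\le1.$$
Also $\varphi\le\min(\ell,\lambda)$. Since $-\partial_ra/a\le1/2\tau$, we have $\partial_r\varphi\le2\lambda/\tau$. Thus $Y=\langle\varphi\rangle$ satisfies $Y'\le\langle\varphi''\rangle+CQ$.

Next we claim that
$$1\le\frac{4\delta^2\beta^2}{a^2}e^{-\ell/a}+\frac\ell{\delta\beta}.$$
This is clear if $\delta\beta\le1$. Otherwise $\delta\beta\le a\le2\delta\beta$, and it follows from $1\le e^{-s}+s$. Multiply by $\lambda/\tau$ and use $\lambda r/t=\lambda\beta^2/\tau$. The result is
$$\frac\lambda\tau\langle1\rangle\le4\delta^2(-Y'+CQ)+\delta^{-1}\omega E.\tag{3.9}$$

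*Closing the estimate.* Integrate over $[r_1,r_2]\subset I_\varepsilon$ and bound the terms of $Q$ as follows.

- For $\ell^{-2}$, use $\ell^{-2}\le\delta\ell^{-3/2}+\mathbf 1_{\ell\le\delta^{-2}}$ and Lemma 10(c).
- For $\lambda/\tau$, use (3.9).
- For the other bracketed terms, and for the term $C_L\langle1\rangle/\tau$ from Lemma 10(c), use (3.4) with $\kappa$ small in terms of $\delta$.

This gives
$$\int Q\le2\delta\int G+C\delta^2\int Q+C_\delta\Big[S(r_1)+Y(r_1)+\int\omega E+\frac\varepsilon{t-r_2}\Big].$$
By (3.8), $\int G\le4S(r_1)+C\int Q$. Fixing $\delta$ small, we obtain
$$\int_{r_1}^{r_2}(G+Q)\le C\Big[S(r_1)+Y(r_1)+\int_{r_1}^{r_2}\omega E+\frac\varepsilon{t-r_2}\Big].\tag{3.10}$$

Take $r_1=1$. Since $S,Y\le E$, (3.2) and (3.8) give
$$E(r_2)\le C(M+\varepsilon)+C\int_1^{r_2}\omega E.$$
The function $\lambda/(\tau\beta)$ is the derivative of $2\lambda\sqrt{r/t\tau}$, so $\int_{I_\varepsilon}\omega\le C$. Gronwall's lemma and (3.10) now prove (3.5).

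If $\varepsilon=1$, then $Y\le\langle1\rangle\le S$ and $\omega\le C(r^{-5/4}+\tau^{-5/4})$. So (3.10) gives (3.6). ∎

**Proposition 12 (lower bound and conservation).** For each $\Lambda\ge1$ there is $R_\Lambda\ge\max(2,C_0^2)$ such that the following hold, with $c,C$ independent of $\Lambda$.

(a) $E(r)\ge c\min(M,\Lambda)$ for $1\le r\le t-R_\Lambda$.

(b) If $M\le\Lambda$, $R\ge R_\Lambda$ and $r,r'\in[R,t-R]$, then
$$|E(r)-E(r')|\le C\Lambda R^{-1/5},\qquad |E(r)-M|\le C\Lambda R^{-1/5}+CR\,\frac{w+\Lambda}t.$$

*Proof.* Take $\varepsilon=1$. If $M\le\Lambda$, then $N\le\tau E\le C\tau\Lambda$ by (3.5). Lemma 10(b) therefore gives, for $R_\Lambda$ large,
$$b\ge-\tau^{1/4}\qquad(1\le r\le t-R_\Lambda).\tag{3.11}$$

(a) First assume $M\le\Lambda$. Let $\varphi=\ell-\sqrt\ell-L$ and $F=\langle\varphi\rangle$. Since $q\le Ce^{-\ell}$, we can fix $L=L(f)$ so that
$$q(\varphi-\varphi')\le q\,(\ell-L)_+\le\tfrac18\ell^{-3/2}.$$
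Here $\varphi'\ge\varphi''=\frac14\ell^{-3/2}$, so the $|\eta|^2$ term in (3.3) is nonnegative. By (3.11) and (3.4),
$$F'\ge\tfrac18G-C\big\langle\tau^{-3/4}+\sqrt\ell/\tau\big\rangle\ge\tfrac1{16}G-C\tau^{-5/4}E.$$
Since $\ell\le2\varphi+C\ell^{-3/2}$, we have $E\le2F+CG$. After enlarging $R_\Lambda$, it follows that $F'\ge-C\tau^{-5/4}F$.

Suppose also that $u_0\le\kappa$, for a small constant $\kappa=\kappa(f)$. Then $\ell(1,\cdot)\ge\log(1/\kappa)$, so $F(1)\ge E(1)/2$. Hence $E(r)\ge F(r)\ge cM$.

For a general datum, concavity of $h$ gives $M[\kappa u_0]\ge\kappa M$. By continuity, choose $\kappa'\in(0,\kappa]$ with $M[\kappa'u_0]=\min(M[\kappa u_0],\Lambda)$. Apply the previous case to $\kappa'u_0$, and use that $E$ is monotone in the datum.

(b) By (3.3),
$$E'=\big\langle|\eta|^2-q(\ell-1)+(b-d)/\tau\big\rangle.$$
Together with (3.8) and (3.11), this gives $|E'|\le CQ$.

By (3.5) there is $r_1\in[R/2,R]$ with $G(r_1)\le C\Lambda/R$. By Hölder's inequality,
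$$S(r_1)\le E(r_1)^{4/5}G(r_1)^{1/5}\le C\Lambda R^{-1/5}.$$
Now (3.6) gives the first estimate.

On $[1,R]$ we have $\tau\ge t/2$ and $\langle1\rangle\le w/\tau$, so $Q\le C(w+\Lambda)/t$. With (3.2), this gives the second estimate. ∎

## 4. Proof of Theorem 1

*Upper bound.* We may assume $M\le1$. Take $\varepsilon=M$, so that $\lambda=\log(e/M)$.

If $t\le2C_0\lambda$, then $u(t,0)\le w\le tM\le C\lambda M$.

Otherwise, at the right endpoint of $I_\varepsilon$ we have $1/\tau-1/t=(C_0\lambda)^{-2}$. Hence
$$\int_{I_\varepsilon}\frac{dr}{\tau^2}=\frac1{(C_0\lambda)^2}-\frac1{t(t-1)}\ge\frac1{2(C_0\lambda)^2}.$$
Since $Q\ge\lambda N/\tau^2\ge\lambda u(t,0)/\tau^2$, (3.5) gives $u(t,0)\le C\lambda M$.

*Lower bound.* Let $r=\max(1,t-R_1)$, so that $1\le\tau\le R_1$. By Proposition 12(a) or (3.2), $E(r)\ge cm$. By (2.1) and Jensen's inequality,
$$h(u(t,0))\ge e^{\tau\Delta}[h(u(r))](0)=\tau e^{-\tau}E(r)\ge cm.$$
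Since $h(u)\le C\sqrt u$, we get $\log(e/u)\le C\log(e/m)$ at $(t,0)$. The lower bound follows.

*Large $M$.* The lower bound gives $u\ge c$ wherever $M\ge1$. Given $\delta$, take $T=T(c,\delta,d,f)$ from (2.3).

If $M(t,x)$ is large, then so is $t$, because $M\le e^t$. By (2.2),
$$M(t-T,x)\ge e^{-9T}\big(M(t,x)-C\big)\ge1$$
once $M(t,x)$ is large enough. Then (2.3) gives $u(t,x)\ge1-\delta$. ∎

## 5. Proof of Theorem 2

For $\mu\in\mathcal M$ let
$$H_\mu(s,x)=\int e^{\xi\cdot x+(1+|\xi|^2)s}\,\mu(d\xi).$$

**Lemma 13.**

(a) If $H_\mu\le H_\nu$ everywhere, then $\mu\le\nu$. In particular, $H_\mu$ determines $\mu$.

(b) Let $\tau_n\to\infty$, let $v_n\ge0$ be uniformly bounded, and suppose $\mathfrak m_{\tau_n}[v_n]\to\mu$. Then $(\tau_n+s)^{-1}P_{\tau_n+s}v_n(x)\to H_\mu(s,x)$ for all $(s,x)$.

*Proof.* (a) We have
$$K_\tau(y)H_\mu(-\tau,y)=\int(4\pi\tau)^{-d/2}e^{-|y-2\tau\xi|^2/4\tau}\,\mu(d\xi).$$
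The image of this density under $y\mapsto y/2\tau$ tends weakly to $\mu$.

(b) For each $\delta>0$, the region $|y|>2(1+\delta)\tau_n$ contributes $o(1)$ both to the measures and to the integrals. For $\xi=y/2\tau$ bounded,
$$K_{\tau+s}(y-x)/K_\tau(y)-e^{\xi\cdot x+(1+|\xi|^2)s}\to0$$
uniformly as $\tau\to\infty$. ∎

For a solution $u$, write $E^u_\tau(s,x)=\tau^{-1}P_\tau[h(u(s-\tau))](x)$. This is the quantity $E$ of Section 3, based at $(s,x)$ and indexed by $\tau$.

**Step 1: the limit exists and is continuous.** Let $u\in\mathcal E$ and fix $(s,x)$. Regard $u$ as a solution of the Cauchy problem started at time $s-t$. By Theorem 1, the corresponding $M$ is at most some $\Lambda\ge1$. This $\Lambda$ is independent of $t$, and depends on $u$ only through a positive lower bound for $1-u(s,x)$.

Let $t\to\infty$ in Propositions 11 and 12(b). We find that $H^u=\lim_{\tau\to\infty}E^u_\tau$ exists, and that
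$$H^u(s,x)\le C\Lambda,\qquad |E^u_\tau(s,x)-H^u(s,x)|\le C\Lambda\tau^{-1/5}\quad(\tau\ge R_\Lambda).\tag{5.1}$$

The measures $\mathfrak m_\tau[h(u(-\tau))]$ thus have bounded mass. By Lemma 13(b), each limit point $\mu$ satisfies $H_\mu=H^u$. Hence $\mu^u$ exists, and $H^u=H_{\mu^u}$.

The map $u\mapsto H^u$ commutes with translations and preserves order. The error in (5.1) is uniform along convergent sequences in $\mathcal E$, so $u\mapsto\mu^u$ is continuous.

**Step 2: identification of limits.** We prove the following claim.

> Let $u_n$ be solutions started at times $-t_n$. Suppose that $\tau_n\to\infty$, $t_n-\tau_n\to\infty$, and $\mathfrak m_{\tau_n}[h(u_n(-\tau_n))]\to\mu\in\mathcal M$. Then every limit point $u$ of $(u_n)$ lies in $\mathcal E$ and satisfies $\mu^u=\mu$.

Limit points exist by parabolic estimates. Fix $(s,x)$. By Lemma 13(b), $E^{u_n}_{\tau_n+s}(s,x)\to H_\mu(s,x)$.

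Choose $\Lambda$ with $c\Lambda>H_\mu(s,x)$. By Proposition 12(a), the quantity $M$ of $u_n$ at this point is at most $\Lambda$ for large $n$. For fixed $\tau\ge R_\Lambda$, Proposition 12(b) then gives, as $n\to\infty$,
$$|E^u_\tau(s,x)-H_\mu(s,x)|\le C\Lambda\tau^{-1/5}.$$
This excludes $u\equiv1$, for which $E_\tau^u=e^\tau/\tau$. It also shows that $H^u=H_\mu$, which proves the claim.

**Step 3: $\mu^u\le\mu^v$ implies $u\le v$.** In this step constants may depend on $u$ and $v$.

Let $u\in\mathcal E$ be nonzero, and regard the brackets based at $(0,0)$ as functions of $\tau$. By (3.5), $E$ is bounded for large $\tau$ and $\int^\infty G\,d\tau<\infty$. So every interval $[\tau,2\tau]$ with $\tau$ large contains a point where $G\le C/\tau$. Hölder's inequality gives $\langle1\rangle\le E^{3/5}G^{2/5}$, and $N$ is nondecreasing in $\tau$. Therefore
$$N\le C\tau^{3/5}.\tag{5.2}$$

Lemma 10(b) now gives $b\ge-C\log\tau$ and $\langle|b|\rangle\to0$. We have
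$$|z_+-\ell|\le|b|,\qquad qz_+\le C\ell^{-3/2}+Cq\log\tau,\qquad \tau\langle q\rangle=\frac{dN}{d\tau}.$$
With (5.2), these imply
$$\langle|z_+-\ell|\rangle\to0,\qquad\int^\infty\langle qz_+\rangle\,d\tau<\infty.\tag{5.3}$$

*The Appell transform.* This change of variables maps the cone $|y|<2\tau$ to a cylinder over $B$. Put
$$\sigma=\frac1{4\tau},\qquad\rho(\sigma,\xi)=(2\tau)^dK_\tau(2\tau\xi)\,u(-\tau,2\tau\xi).$$
A direct computation gives
$$\rho_\sigma=\Delta\rho-k,\qquad k=4\tau^2q\rho\ge0.$$
Let $\psi_0=1-|\xi|^2=z/\tau$. By (5.2) and (5.3),
$$\rho\,\psi_0\mathbf 1_B\,d\xi\to\mu^u\ \text{ as }\sigma\to0,\qquad\int_0^{1}\!\!\int_B(\rho+k\psi_0)\,d\xi\,d\sigma<\infty.\tag{5.4}$$

For smooth $\psi$ vanishing on $\partial B$, Green's formula gives
$$\frac d{d\sigma}\int_B\rho\psi=\int_B\rho(\psi_\sigma+\Delta\psi)-\int_{\partial B}\rho\,\partial_n\psi-\int_Bk\psi.\tag{5.5}$$
Take $\psi=\psi_0$, for which $\partial_n\psi_0=-2$. Then (5.4) shows that $\int_0^1\int_{\partial B}\rho<\infty$. Consequently
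$$\epsilon_u(\sigma_0):=\int_0^{\sigma_0}\Big(2\int_{\partial B}\rho+\int_Bk\psi_0\Big)d\sigma\to0\qquad\text{as }\sigma_0\to0.$$

*From weak to strong convergence.* Let $\chi\in C_c^\infty(B)$ with $0\le\chi\le\psi_0$. Solve $\psi_\sigma+\Delta\psi=0$ on $[0,\sigma_0]\times B$ with zero boundary values and $\psi(\sigma_0)=\chi$.

Since $\psi_0$ is superharmonic, $0\le\psi\le\psi_0$, and hence $|\partial_n\psi|\le2$. The ratio $\psi/\psi_0$ extends continuously to $[0,\sigma_0]\times\bar B$. By (5.4) and (5.5),
$$\Big|\int_B\rho(\sigma_0)\chi-\int\frac{\psi(0,\cdot)}{\psi_0}\,d\mu^u\Big|\le\epsilon_u(\sigma_0).$$
This holds trivially for the zero solution as well.

Now suppose $\mu^u\le\mu^v$. Subtract the estimates for $u$ and $v$, and take the supremum over $\chi$. We get
$$\int_B(\rho^u-\rho^v)_+(\sigma_0)\,\psi_0\le\epsilon_u(\sigma_0)+\epsilon_v(\sigma_0).$$
In terms of $D_\tau=(u-v)_+(-\tau,\cdot)$, this and (5.2) say
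$$\frac1\tau\int K_\tau D_\tau z_+\to0,\qquad\int K_\tau D_\tau\le C\tau^{3/5}.\tag{5.6}$$

*Comparison.* Let $V_\tau$ solve (1.1) with datum $D_\tau$, and let $M_\tau$ be its quantity $M(\tau,0)$. Write $\bar D=e^\Delta D_\tau$, and write $z_\tau$ for $z$ at parameter $\tau$. Since $(1-\Delta)K_\tau=K_\tau(z_\tau+d/2)/\tau$,
$$e\int K_{\tau-1}z_{\tau-1}\bar D\le(\tau-1)\int D_\tau(1-\Delta)K_\tau\le\int K_\tau D_\tau\big((z_\tau)_++d/2\big).$$
Apply Lemma 10(b) to $\bar D$, with parameter $\tau-1$ and $\varepsilon=1$. By (5.6),
$$M_\tau=\frac e\tau\int K_{\tau-1}h(\bar D)\le\frac1\tau\int K_\tau D_\tau z_++C\tau^{-2/5}\log\tau\to0.$$
By Theorem 1, $V_\tau(\tau,0)\to0$.

Extend $f$ by zero beyond $1$. Since $f(u)/u$ is nonincreasing, $f$ is subadditive, so a sum of solutions is a supersolution, as in [7, 9]. Hence $u(0,0)\le v(0,0)+V_\tau(\tau,0)$, and so $u(0,0)\le v(0,0)$.

Translations preserve the hypothesis $\mu^u\le\mu^v$, so $u\le v$ everywhere. In particular, $u\mapsto\mu^u$ is injective.

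**Step 4: atomic measures.** For $\xi\in\bar B$, there is a solution $0<V<1$ that is an increasing function of $\xi\cdot x+(1+|\xi|^2)s$. For $\xi\ne0$ it is the planar front of speed $|\xi|+1/|\xi|\ge2$. For $\xi=0$ it solves $V'=f(V)$.

The function $H^V$ has the same translation invariances as $V$. Hence every $\xi'$ in the support of $\mu^V$ satisfies
$$\frac{\xi'}{1+|\xi'|^2}=\frac{\xi}{1+|\xi|^2},$$
which in $\bar B$ forces $\xi'=\xi$. By injectivity, $\mu^V\ne0$. Time shifts of $V$ therefore realize every $m\delta_\xi$ with $m>0$.

To find the normalization when $|\xi|=1$, take $V=\Phi(-\xi\cdot x-2s)$. Then
$$E^V_\tau(0,0)=\tau^{-1}\,\mathbb E\big[e^Zh(\Phi(Z))\big],\qquad Z\sim\mathcal N(0,2\tau).$$
The function $e^zh(\Phi(z))$ is bounded for $z\le0$ and asymptotic to $z^2$ at $+\infty$. So $E_\tau^V(0,0)\to1$, which gives the formula in Theorem 2.

Next, let finitely many $V_i$ have measures $m_i\delta_{\xi_i}$, with the $\xi_i$ distinct. Solve the equation from $\max_iV_i(-n,\cdot)$ at time $-n$, and pass to a subsequential limit. This gives an entire solution with
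$$\max_iV_i\le u\le\min\Big(1,\sum_iV_i\Big).$$
It is not identically $1$, because $V_i(s,0)\to0$ as $s\to-\infty$. Since $h$ is increasing and subadditive, $m_j\delta_{\xi_j}\le\mu^u\le\sum_im_i\delta_{\xi_i}$ for each $j$. Thus $\mu^u=\sum_im_i\delta_{\xi_i}$.

**Step 5: conclusion.** Suppose $u_n\in\mathcal E$ and $\mu^{u_n}\to\mu$. Choose $\tau_n\to\infty$ so fast that $\mathfrak m_{\tau_n}[h(u_n(-\tau_n))]\to\mu$. By Step 2 with $t_n=2\tau_n$, and by injectivity, $u_n$ converges to the unique $u\in\mathcal E$ with $\mu^u=\mu$.

So the range is closed and the inverse is continuous. The range is dense by Step 4, hence it is all of $\mathcal M$. ∎

## 6. Proof of Theorem 3

(a) Suppose the statement fails along a sequence with $r_n\to\infty$ and $t_n-r_n\to\infty$. Translate $(t_n,x_n)$ to the origin, and write $\mu_n=\mu_{r_n,t_n,x_n}$. After passing to a subsequence, there are two cases.

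*Case 1: $\mu_n\to\mu\in\mathcal M$.* Then $u_n\to U_\mu$ by Step 2, and $U_{\mu_n}\to U_\mu$ by Theorem 2. This is a contradiction.

*Case 2: the mass of $\mu_n$ tends to infinity.* Then $M\to\infty$ by (3.5), so $u_n(0,0)\to1$ by Theorem 1. Also $U_{\mu_n}(0,0)\to1$, by the first bound in (5.1). By compactness and the strong maximum principle, both sequences tend to $1$ locally uniformly. This is again a contradiction.

(b) Translate as before, and let $u$ be a limit point. Fix $(s,y)$. By Lemma 13(b), the quantity $M$ of $u_n$ at this point tends to $H_\nu(s,y)$.

Fix $\varepsilon\in(0,1]$ and $\Lambda>1+H_\nu(s,y)$. Propositions 11 and 12(a) give, for all large $\tau$,
$$cH_\nu(s,y)\le E^u_\tau(s,y)\le C\big(H_\nu(s,y)+\varepsilon\big).$$
Hence $u\in\mathcal E$ and $cH_\nu\le H^u\le CH_\nu$. By Lemma 13(a), $c\nu\le\mu^u\le C\nu$.

Now suppose $w_n(t_n,x_n)=o(t_n)$. Lemma 13(b), applied to the initial data with limit measure $0$, gives $w_n(t_n+s,x_n+y)=o(t_n)$. The second estimate of Proposition 12(b), with $R=\tau$, then yields
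$$|E^u_\tau(s,y)-H_\nu(s,y)|\le C\Lambda\tau^{-1/5}.$$
So $H^u=H_\nu$, and $u=U_\nu$. ∎

## 7. Proofs of the corollaries

In this section constants may also depend on the parameters in the hypotheses.

**Proof of Corollary 4.** Thickness gives $\bar u_0\ge c$ on $A$. Since $\sqrt{\ell(1,\cdot)}$ is $1$-Lipschitz and $\bar u_0\le u(1)\le e\bar u_0$,
$$\log(e/\bar u_0(y))\le C(1+|y-y'|^2)\qquad(y\in\mathbb R^d,\ y'\in A).$$
Hence $h(\bar u_0(y))\le C\int_AK_1(y-y')(1+|y-y'|^2)\,dy'$. Gaussian integration and (2.2) give
$$\frac wt\le M\le\frac Ct\int_AK_t(x-y')\Big(1+\frac{|x-y'|^2}{t^2}\Big)dy'\le C\frac wt+Ce^{-t}.\tag{7.1}$$
This proves (a).

For (b), we may assume that $M(t_n,x_n)$ is bounded, since otherwise the limit is $1$. Pass to a subsequence along which $\nu_{t_n,x_n}\to\nu$ and $\mathfrak m_{t_n}[\mathbf 1_A(x_n+\cdot)]\to\nu'$. By (7.1), Lemma 13 and Theorem 3(b), the limit is $U_\mu$ with $c\nu'\le\mu\le C\nu'$. Thus every $\xi\in\operatorname{supp}\mu$ is a limit of points $(y_n-x_n)/2t_n$ with $y_n\in A$.

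Let $D_n=\operatorname{dist}(x_n,A)$. By thickness,
$$Ct_n\ge w(t_n,x_n)\ge c\,t_n^{-d/2}\exp\Big(t_n-\frac{(D_n+R_0+1)^2}{4t_n}\Big).$$
So $\liminf D_n/2t_n\ge1$, which forces $|\xi|=1$. This proves (b).

For (c), suppose $\mu\ne0$. The previous two paragraphs give $D_n/2t_n\to1$. Let $a_n\in\bar A$ be a nearest point to $x_n$, and assume $(a_n-x_n)/2t_n\to\theta$, so that $|\theta|=1$. If $\xi\in\operatorname{supp}\mu$ and $\xi\ne\theta$, then
$$\liminf_n\mathcal O(x_n)\ge\frac{1-\theta\cdot\xi}{|\xi-\theta|}>0,$$
contrary to the hypothesis. Hence $\mu=m\delta_\theta$, and $U_\mu$ is a planar front of minimal speed. ∎

**Proof of Corollary 5.** (a) The subgraph is thick, and $u$ is strictly decreasing in $x_d$. At $x=(x',2t+a)$,
$$\frac wt=\frac1{t(4\pi t)^{d/2}}\int e^{-|x'-y'|^2/4t}\int_{-\infty}^{\gamma(y')}e^{y_d-a-(y_d-a)^2/4t}\,dy_d\,dy'.$$
For $a=O(\log t)$, bounded $x'$ and large $t$, this is comparable to
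$$t^{-3/2}e^{-a}\big(e^{t\Delta_{x'}}e^\gamma\big)(x').$$
For the upper bound, drop the square in the inner exponent. For the lower bound, restrict to $|y'|\le t$ and $\gamma(y')-1<y_d<\gamma(y')$, where $(y_d-a)^2/4t=o(1)$. The region $|y'|>t$ contributes negligibly to $e^{t\Delta_{x'}}e^\gamma$.

Since $\log(e^{t\Delta_{x'}}e^\gamma)(x')=O(\log t)$, the claim follows from (7.1) and Theorem 1.

(b) For each $\delta>0$, the function $\gamma$ lies between $\gamma_\pm=(\alpha\pm\delta)\log(2+|x'|)\pm C_\delta$. For these functions,
$$\big(e^{t\Delta_{x'}}e^{\gamma_\pm}\big)(x')=t^{\frac12\max(\alpha\pm\delta,\,1-d)+o(1)}.$$
Apply (a) and the comparison principle, and let $\delta\to0$. ∎

**Proof of Corollary 6.** By dominated convergence, $\bar u_0(y)\sim e\,u_0(y)$ as $|y|\to\infty$. So $h(\bar u_0(y))\sim e|y|u_0(y)$.

Let $x=(2t+s)\theta$ with $|\theta|=1$ and $s=O(\log t)$. With $\tau=t-1$,
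$$K_\tau(x-y)=(4\pi\tau)^{-d/2}\exp\Big(-s-2+\theta\cdot y-\frac{|y-(s+2)\theta|^2}{4\tau}\Big).$$
In the integral defining $M$, the region $|y|>t^{2/3}$ is negligible. Elsewhere the last term in the exponent equals $-|y|^2/4t+o(1)$. Laplace's method gives, uniformly in $\theta$,
$$\int_{|y|=\varrho}e^{\theta\cdot y-|y|}a(y/|y|)\,dS\sim(2\pi\varrho)^{(d-1)/2}a(\theta)\qquad(\varrho\to\infty).$$
Also,
$$\int_1^\infty\varrho^{\kappa-1}e^{-\varrho^2/4t}\,d\varrho\sim2^{\kappa-1}\Gamma_\kappa(t)\to\infty,$$
so bounded $y$ are negligible too. Collecting the constants,
$$M(t,x)\sim a(\theta)\,e^{X(t)-|x|}.$$

The corresponding integral for $w/t$ has one less power of $|y|$, so $w/t=o(M)$. The measure $\nu_{t,x}$ concentrates at $-\theta$. Theorems 2 and 3(b) therefore give the result wherever $|x|-X(t)$ stays bounded.

Finally, $h(\bar u_0)$ is comparable to $(R+|y|)^{k+1}e^{-|y|}$, which is radially decreasing for large $R$. Hence $M(t,\cdot)$ is comparable to a radially decreasing function, uniformly in $t$. It follows that $M\to\infty$ when $|x|-X(t)\to-\infty$, and $M\to0$ when $|x|-X(t)\to+\infty$. Theorem 1 covers both regions. ∎
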